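\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}[1]{\langle #1\rangle}
\newtheorem{definition}{Definition}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}

\title{Power-law correlations in the steady states of anisotropic zero-range processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction, setting, and main results}

\subsection{Introduction}

This article is about a translation-invariant particle system on $\Z^d$ with a weak on-site interaction, whose steady states have correlations that decay exactly like $|x|^{-d}$.

\medskip

In thermal equilibrium, a weak short-range interaction produces exponentially decaying correlations. Out of equilibrium this need not be so. Spohn \cite{Sp83} computed long-range correlations for the exclusion process driven by boundary reservoirs, where they vanish as the system grows. Power-law correlations that survive in infinite volume were then seen in simulations of driven lattice gases \cite{ZWLV}. Garrido, Lebowitz, Maes and Spohn \cite{GLMS}, and Grinstein, Lee and Sachdev \cite{GLS}, explained them by postulating that large-scale density fluctuations obey
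$$
\partial_tY=\sum_i\alpha_i\,\partial_i^2Y+\sum_i\sqrt{2\sigma_i}\,\partial_i\dot W_i ,
$$
with independent white noises $\dot W_i$. The stationary solution has spectral density $\sum_i\sigma_i\xi_i^2/\sum_i\alpha_i\xi_i^2$. Detailed balance forces the ratios $\sigma_i/\alpha_i$ to coincide. If they differ, the spectral density is discontinuous at the origin and the covariance is a quadrupole field of size $|x|^{-d}$. The conjecture of \cite{GLMS,GLS} is that this is the generic behavior of conservative anisotropic dynamics without detailed balance in dimension $d\ge2$; see also \cite{Sp91,ELS}.

\medskip

To our knowledge, the conjecture has been verified only when the equations for the two-point function close, as they do for linear models, or in a kinetic limit \cite{Ma}. A basic interacting model for which they do not close is the anisotropic zero-range process. It was studied by Maes and Redig \cite{MR}; see \cite{vB} for a related model. They expanded the correlations around independent random walks and proved convergence of the series for short times. They then derived the law $|x|^{-d}$ formally, by letting time tend to infinity term by term. The obstacle to a proof is that the steady state is unknown. Rigorous results on relaxation and fluctuations usually start from an explicit invariant measure \cite{KL,JLQY}, or from a comparison with a product measure \cite{GJMM}.

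\medskip

Here we prove the prediction of Maes and Redig in every dimension $d\ge 2$ and at every density. We construct the steady states, show that they are unique, determine the pointwise asymptotics of the covariance of any two local observables, and show that the fluctuation field is asymptotically Gaussian. As in \cite{MR} the interaction is weak. Its strength is fixed, and its admissible range depends on the dimension only. We do not treat strong interactions, or exclusion dynamics such as the two-temperature lattice gas.

\medskip

The method comes from stochastic homogenization. Gloria and Otto \cite{GO}, developing an idea of Naddaf and Spencer \cite{NS}, bound the fluctuations of a corrector by combining a spectral gap estimate with a sensitivity estimate. The sensitivity solves a linear equation with random coefficients. They control it by a regularity theory that sees only the ellipticity ratio, and they make up for the roughness of this bound by a further probabilistic argument. We follow this plan, with the Poisson clocks of the dynamics in the role of the medium. The sensitivity to one additional particle solves a parabolic equation in non-divergence form, and Calder\'on--Zygmund theory takes the place of De Giorgi's. The resulting bounds miss the diffusive ones by a factor $t^\delta$. They still give a spectral gap estimate for the unknown steady state, in $\ell^{3/2}$ rather than $\ell^2$. Applied to the sensitivity itself, this estimate gains a power of $t$ that outweighs the loss.

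\medskip

Several ingredients have precedents for explicit measures. Parabolic sensitivity estimates appear in \cite{GNO}. Covariance asymptotics are obtained by Calder\'on--Zygmund theory at small contrast in \cite{CS}, and for the corrector in \cite{MO}. Applying a Poincar\'e inequality to a derivative is the idea of second-order Poincar\'e inequalities \cite{Ch}. The uniqueness argument is the coupling argument of Liggett \cite{Li76} and Andjel \cite{An}.

\subsection{Setting}

Throughout, $d\ge2$ and $e$ runs over the vectors $\pm e_1,\dots,\pm e_d$. We write $\nabla_eu(x)=u(x+e)-u(x)$ and $\Delta_i=\Delta_{\pm e_i}=\nabla_{e_i}+\nabla_{-e_i}$. The indicator function of a site $y$ is $1_y$.

\begin{definition}\mbox{}\\
{\sc Rates}. We are given functions $g_1,\dots,g_d$ on $\mathbb N_0$ with $g_i(0)=0$, whose increments $a_i(n):=g_i(n+1)-g_i(n)$ satisfy
\begin{equation}\label{small}
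|a_i(n)-1|\le\e_0\qquad\mbox{for all }i,n.
\end{equation}
The number $\e_0=\e_0(d)\in(0,\frac12]$ is fixed in Lemma~\ref{Lker}. For $e=\pm e_i$ we put $g_e=g_i$ and $a_e=a_i$.

\smallskip
{\sc Observables}. Let $w(x)=(1+|x|)^{-d-1}$, and let $\Omega$ be the set of $\eta\in\mathbb N_0^{\Z^d}$ with $|\eta|_w:=\sum_xw(x)\eta(x)<\infty$. For a function $F$ of configurations with finitely many particles, put
$$D_yF(\eta)=F(\eta+1_y)-F(\eta),$$
and denote the supremum norm by $\|\cdot\|$. We call $F$ \emph{admissible} if $\|D_yF\|\le Cw(y)$ for some $C$, and then extend it to $\Omega$ by $F(\eta)=\lim_RF(\eta1_{B_R})$. It is \emph{local} if, in addition, it depends on finitely many sites. Examples are $n_x(\eta):=\eta(x)$ and $g_i(n_x)$. The translate of $F$ by $x$ is $\tau_xF(\eta)=F(\eta(x+\cdot))$.

\smallskip
{\sc Dynamics}. To each $(x,e,n)$ with $n\ge1$ attach an independent Poisson clock of rate $a_e(n-1)$. When it rings and $\eta(x)\ge n$, a particle jumps from $x$ to $x+e$. This evolution preserves the order of finite configurations. For $\eta\in\Omega$, the process $\eta_t$ is the increasing limit of the evolutions of $\eta1_{B_R}$, as in \cite{Li73,An}. We write $P_tF(\eta)=E_\eta F(\eta_t)$ and
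\begin{gather*}
\nabla_{x,e}F(\eta)=F(\eta-1_x+1_{x+e})-F(\eta),\\
LF=\sum_{x,e}g_e(n_x)\nabla_{x,e}F,\qquad
\Gamma(F,G)=\sum_{x,e}g_e(n_x)\,\nabla_{x,e}F\,\nabla_{x,e}G .
\end{gather*}
\end{definition}

Note that for $\eta(x)\ge1$
\begin{equation}\label{jump}
\nabla_{x,e}F(\eta)=(D_{x+e}F-D_xF)(\eta-1_x).
\end{equation}
A probability measure on $\Omega$ is \emph{stationary} if it is invariant under $P_t$. The word \emph{ergodic} refers to translations, and the \emph{density} is the expectation of $n_0$. We denote by $\pi_\rho$ the product Poisson measure of density $\rho$.

\begin{remark}
If the $g_i$ are proportional to each other, the process has reversible product measures. Otherwise detailed balance fails: take $n$ particles at the origin, lead one of them around an empty plaquette, and compare the products of the rates in the two orientations.
\end{remark}

\begin{definition}
Given a trajectory $(\eta_t)$, let $K_{s,t}(y,x)$ be the probability that the walk with jump rates $a_e(\eta_u(z))$ from $z$ to $z+e$ at time $u$, started from $y$ at time $s$, is at $x$ at time $t$.
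\end{definition}

The estimates below rest on two identities.

\begin{lemma}\label{Lbasic}
If $F,G$ are admissible, so is $P_tF$, and $\partial_tP_tF=LP_tF=P_tLF$. Moreover, the following hold on $\Omega$.

\smallskip\noindent
{\sc Sensitivity}.
\begin{equation}\label{sens}
D_yP_tF(\eta)=E_\eta\sum_xK_{0,t}(y,x)\,D_xF(\eta_t).
\end{equation}
{\sc Covariance}.
\begin{equation}\label{cov}
P_T(FG)-P_TF\,P_TG=\int_0^TP_{T-t}\Gamma(P_tF,P_tG)\,dt .
\end{equation}
\end{lemma}

\subsection{Main results}

From now on, $\lesssim$ and $O(\cdot)$ hide constants that depend only on $d$, on an upper bound for the density $\rho$, and on the supports and Lipschitz constants of the local functions involved. They are uniform over all rates satisfying \eqref{small}.

\begin{theorem}\label{T}
Assume \eqref{small} and let $\rho>0$.

\smallskip\noindent
(i) There is exactly one translation-invariant, ergodic, stationary probability measure $\nu_\rho$ of density $\rho$. It is the weak limit of $\pi_\rho P_t$ as $t\uparrow\infty$. For local $F$, the function $\bar F(\rho):=\nu_\rho(F)$ is continuously differentiable.

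\smallskip\noindent
(ii) Let $\ex{\cdot\,;\cdot}$ be the covariance under $\nu_\rho$. Set
$$\Phi_i(\rho):=\nu_\rho(g_i(n_0)),\qquad \chi_i:=\Phi_i/\Phi_i',\qquad |x|_\rho^2:=\sum_ix_i^2/\Phi_i'.$$
Then for local $F,G$ and $x\ne0$
\begin{equation}\label{main}
\ex{F;\tau_xG}=\bar F'(\rho)\,\bar G'(\rho)\,Q(x)+O\big(|x|^{-d-\frac1{20}}\big),
\end{equation}
where
$$
Q(x)=\frac{1}{|\mathbb S^{d-1}|\,(\Phi_1'\cdots\Phi_d')^{1/2}\,|x|_\rho^{d}}\;
\sum_{i=1}^d\chi_i\Big(1-\frac{d\,x_i^2}{\Phi_i'\,|x|_\rho^2}\Big).
$$
(iii) For $f\in C_c^\infty(\R^d)$, the law of $\lambda^{-d/2}\sum_xf(x/\lambda)(n_x-\rho)$ under $\nu_\rho$ converges as $\lambda\uparrow\infty$ to the centered Gaussian law of variance
$$
\int_{\R^d}S(\xi)|\hat f(\xi)|^2\frac{d\xi}{(2\pi)^d},\qquad
S(\xi)=\frac{\sum_i\Phi_i\,\xi_i^2}{\sum_i\Phi_i'\,\xi_i^2}.
$$
\end{theorem}

Evaluating $Q$ on the axes shows that $Q\equiv0$ if and only if $\chi_1=\dots=\chi_d$. In every other case the density correlations take both signs and are not absolutely summable. The next statement says that this is the typical situation.

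\begin{corollary}\label{C}
Let $g_i(n)=n+\e h_i(n)$, where $h_i(0)=0$ and $|h_i(n+1)-h_i(n)|\le1$. Put $\psi_i(\rho)=\pi_\rho(h_i(n_0))$. Then for every $\rho>0$
$$
\chi_i=\rho+\e\big(\psi_i(\rho)-\rho\,\psi_i'(\rho)\big)+o(\e)\qquad\mbox{as }\e\to0 .
$$
If some difference $h_i-h_j$ is not linear, then for every $\rho$ outside a discrete set, $Q\not\equiv0$ for all sufficiently small $\e\neq0$.
\end{corollary}

For $h_1(n)=\min\{n,1\}$ and $h_2=\dots=h_d=0$ we have $\psi_1-\rho\psi_1'=1-(1+\rho)\exp(-\rho)>0$, so no density is exceptional.

\medskip

Theorem~\ref{T} rests on a quantitative form of the Boltzmann--Gibbs principle of Brox and Rost \cite{BR}, valid without reversibility: once its projection on the density is removed, a local function has summable correlations.

\begin{proposition}\label{P}
For local $F,G$ and $\tilde F:=F-\bar F'(\rho)\,n_0$,
\begin{gather}
|\ex{\tilde F;\tau_xG}|\lesssim(1+|x|)^{-d-\frac1{15}},\qquad \sum_x\ex{\tilde F;n_x}=0,\label{P1}\\
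\sum_x|\ex{P_s\tilde F;\tau_xG}|\lesssim(1+s)^{-\frac1{30}}\qquad\mbox{for }s\ge0.\label{P2}
\end{gather}
\end{proposition}

\section{Auxiliary results}

We fix $\delta:=10^{-3}$ and use the majorant
$$
H_t(x):=(1+t)^{-\frac d2}\Big(1+\frac{|x|}{\sqrt{1+t}}\Big)^{-d-2}.
$$
It has the elementary properties
\begin{equation}\label{H}
\|H_t\|_{\ell^p}\lesssim(1+t)^{-\frac d2(1-\frac1p)},\qquad H_s*H_t\lesssim H_{s+t},\qquad \sum_x|x|H_t(x)\lesssim\sqrt{1+t},
\end{equation}
and $H_t(x+y)\lesssim H_t(x)$ for $|y|\lesssim\sqrt{1+t}$.

\medskip

The first estimate is deterministic. Up to a factor $t^\delta$, the kernel $K$ behaves like the heat kernel.

\begin{lemma}\label{Lker}
There is $\e_0(d)>0$ such that, for any measurable coefficients with $|a_i(t,x)-1|\le\e_0$, the kernel $K=K_{s,s+t}(y,x)$ of the walk with generator $\sum_ia_i\Delta_i$ satisfies
$$
K+(1+t)^{\frac12}|\nabla_eK|+(1+t)|\Delta_eK|\lesssim(1+t)^\delta H_t(y-x).
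$$
The differences act on the variable $y$.
\end{lemma}

Together with \eqref{sens}, this gives for admissible $F$
\begin{multline}\label{first}
\|D_yP_tF\|+(1+t)^{\frac12}\|\nabla_eD_yP_tF\|+(1+t)\|\Delta_eD_yP_tF\|\\
\lesssim(1+t)^\delta\sum_xH_t(y-x)\|D_xF\|,
\end{multline}
where again the differences act on $y$. For local $F$, the right-hand side is $\lesssim(1+t)^\delta H_t(y)$.

\medskip

These bounds produce the steady state along with a spectral gap estimate. We write $\ex{\cdot}_r$ for the expectation under $\mu_r:=\pi_\rho P_r$, and we set $\mu_\infty:=\nu_\rho$ and $\ex{\cdot}:=\ex{\cdot}_\infty$.

\begin{lemma}\label{Lsg}
There is exactly one measure $\nu_\rho$ as in Theorem~\ref{T}(i), and $\ex{G}_r\to\ex{G}$ as $r\uparrow\infty$ for admissible $G$. For all $r\in[0,\infty]$ and all admissible $F,G$,
\begin{align}
\ex{G;G}_r&\lesssim\Big(\sum_y\|D_yG\|^{\frac32}\Big)^{\frac43},\label{SG}\\
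\ex{F;G}&=\int_0^\infty\ex{\Gamma(P_tF,P_tG)}\,dt,\label{rep}\\
|\nu_{\rho'}(G)-\nu_\rho(G)|&\le|\rho'-\rho|\sum_y\|D_yG\|.\label{lip}
\end{align}
\end{lemma}

To apply \eqref{SG} to the sensitivity itself, we need to know how one additional particle affects another.

\begin{lemma}\label{Lsec}
For local $F$,
\begin{equation}\label{second}
\Big(\sum_z\|D_zD_yP_tF\|^{\frac32}\Big)^{\frac23}\lesssim(1+t)^{-\frac14}H_t(y).
\end{equation}
In particular, for all $r\in[0,\infty]$,
\begin{equation}\label{conc}
\big\|D_yP_tF-\ex{D_yP_tF}_r\big\|_{L^2(\mu_r)}\lesssim(1+t)^{-\frac14}H_t(y).
\end{equation}
\end{lemma}

This concentration makes the sensitivities of all local functions proportional at large times.

\begin{lemma}\label{Lresp}
Let $F$ be local. Then $\bar F$ is continuously differentiable and $|\bar F'|\le\sum_y\|D_yF\|$. On bounded sets of densities, $\bar F'$ has a modulus of continuity that is independent of the rates. Moreover,
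\begin{equation}\label{resp}
\|D_yP_t\tilde F\|_{L^2(\nu_\rho)}\lesssim(1+t)^{-\frac2{25}}H_t(y).
\end{equation}
\end{lemma}

Applying the bound on $\bar F'$ to $F=g_i(n_0)-n_0$ shows that $|\Phi_i'-1|\le\e_0$.

\section{Proofs}

We shall use twice the following consequence of telescoping, valid for every integer $N\ge1$:
\begin{equation}\label{interp}
|\nabla_eu(y)|\le\frac{|u(y)|+|u(y+Ne)|}{N}+\sum_{j=1}^N|\Delta_eu(y+je)|.
\end{equation}

\bigskip

{\sc Proof of Lemma \ref{Lbasic}}.

{\bf Step 1}. Finite configurations. The process is then a Markov chain with bounded jump rate. Hence the Kolmogorov equations hold, and \eqref{cov} follows by differentiating $t\mapsto P_{T-t}(P_tF\,P_tG)$.

Run $\eta$ and $\eta+1_y$ with the same clocks. At time $t$ they differ by one particle, the second-class particle, whose position we call $Z_t$. It jumps by $e$ when the clock $(Z_t,e,\eta_t(Z_t)+1)$ rings. Rings of clocks above the current occupation number have no effect on $\eta_t$. So, given the trajectory $(\eta_t)$, the process $Z$ is the walk with kernel $K$. Since $D_yP_tF(\eta)=E\,D_{Z_t}F(\eta_t)$, this proves \eqref{sens}.

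The rates of $Z$ are bounded, so that $E\,w(Z_t)\le\exp(Ct)\,w(y)$. Thus $P_tF$ is admissible. Adding the particles one at a time, we also get $E_\eta|\eta_t|_w\le\exp(Ct)|\eta|_w$.

\medskip

{\bf Step 2}. Passage to $\Omega$. For $t\le T$, the functions $P_tF$, $LP_tF$ and $\Gamma(P_tF,P_tG)$ are bounded by $C_T(1+|\cdot|_w)$. Identity \eqref{cov} for $F=G=|\cdot|_w$ and monotone convergence show that $E_\eta|\eta_T|_w^2<\infty$ on $\Omega$. The kernels $K$ associated with $\eta1_{B_R}$ converge by Duhamel's formula, because their coefficients converge pointwise. All identities therefore extend to $\Omega$ by dominated convergence.

\bigskip

{\sc Proof of Lemma \ref{Lker}}.

After a translation and a reversal of time, we have to estimate the solution of
$$\partial_tu=\sum_ia_i\Delta_iu,\qquad u(0)=1_0,$$
which we may take to be defined for all $t\ge0$. Put $\sigma=\delta/3$, $M=(d+2)^2/\sigma$ and $p=(d+2)/(2\sigma)$.

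\medskip

{\bf Step 1}. A barrier. We claim that for small $\e_0$
\begin{equation}\label{bar}
0\le u(t,y)\lesssim(1+t)^{-\frac d2+\sigma}\Big(1+\frac{|y|}{\sqrt{1+t}}\Big)^{-\frac M2}.
\end{equation}
Let $\phi(z)=(1+|z|^2/M)^{-M/4}$ and $U(t,y)=t^{-d/2+\sigma}\phi(y/\sqrt t)$. With $z=y/\sqrt t$ and $\theta=|z|^2/(M+|z|^2)\in[0,1)$, a computation gives
$$
\frac tU\Big(\partial_tU-\sum_i\partial_i^2U\Big)=\sigma-\frac d2\theta-\theta(1-\theta)+\frac M4\theta^2
\ge\sigma-\frac{(d/2+1)^2}{M}\ge\frac\sigma2 .
$$
The derivatives of $\phi$ up to order four are bounded by $C\phi$, and $\phi(z+z')\le C\phi(z)$ for $|z'|\le1$. Hence for $t\ge1$
$$\Big|\sum_ia_i\Delta_iU-\sum_i\partial_i^2U\Big|\le C\Big(\e_0+\frac1t\Big)\frac Ut .$$
For small $\e_0$ and large $t_0$, the function $U(t_0+\cdot,\cdot)$ is thus a supersolution. The maximum principle gives \eqref{bar}.

\medskip

{\bf Step 2}. Second differences. We use the discrete parabolic Calder\'on--Zygmund estimate: for every Lipschitz, compactly supported $v\colon\R\to\ell^p(\Z^d)$,
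$$
\sum_i\|\Delta_iv\|_{L^p(\R\times\Z^d)}\le C(d,p)\,\Big\|\partial_tv-\sum_i\Delta_iv\Big\|_{L^p(\R\times\Z^d)} .
$$
It follows from the Marcinkiewicz multiplier theorem, or from maximal regularity \cite{La} and the boundedness of the discrete second-order Riesz transforms \cite{DP}. If $\e_0C(d,p)\le\frac12$, the same estimate holds, with twice the constant, when $\sum_ia_i\Delta_i$ replaces $\sum_i\Delta_i$ on the right.

Let $T\ge2$. We take for $v$ the product of $u$ with a cut-off in time that equals one on $[T-1,T]$, is supported in $[T/4,2T]$, and has slope $\lesssim1/T$. By \eqref{bar},
$$
\sum_i\|\Delta_iu\|_{L^p([T-1,T]\times\Z^d)}\lesssim T^{-1}\,T^{-\frac d2+\sigma+\frac{d+2}{2p}}=T^{-\frac d2-1+2\sigma}.
$$
Since $\partial_t\Delta_iu=\Delta_i\sum_ja_j\Delta_ju$, Gronwall's lemma gives $\sum_i\|\Delta_iu(T)\|_{\ell^p}\lesssim\sum_i\|\Delta_iu(t)\|_{\ell^p}$ for $t\in[T-1,T]$. Therefore
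\begin{equation}\label{sup2}
|\Delta_iu(T,y)|\lesssim T^{-\frac d2-1+2\sigma}.
\end{equation}

\medskip

{\bf Step 3}. Conclusion. The right-hand side of \eqref{bar} also bounds $|\Delta_iu|$ and $|\nabla_eu|$, which settles the case $t\le2$. For $t\ge2$, take the geometric mean of \eqref{sup2} and \eqref{bar} with weights $1-\sigma$ and $\sigma$. Since $\sigma M/2\ge d+2$, we obtain $|\Delta_iu(t,y)|\lesssim t^{-1+3\sigma}H_t(y)$. The bound on $\nabla_eu$ then follows from \eqref{interp} with $N=\lceil\sqrt t\,\rceil$.

\bigskip

{\sc Proof of Lemma \ref{Lsg}}.

{\bf Step 1}. The spectral gap estimate for $r<\infty$. By translation invariance the density is conserved, so that $\ex{g_e(n_x)}_t\le2\rho$. Let $b(y)=\|D_yG\|$. We integrate \eqref{cov} against $\pi_\rho$ and use the Poincar\'e inequality $\ex{V;V}_0\le\rho\sum_y\ex{(D_yV)^2}_0$ of the Poisson measure. By \eqref{jump} and \eqref{first},
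\begin{align*}
\ex{G;G}_r&=\ex{P_rG;P_rG}_0+\int_0^r\ex{\Gamma(P_tG,P_tG)}_{r-t}\,dt\\
&\lesssim(1+r)^{2\delta}\|H_r*b\|_{\ell^2}^2+\int_0^\infty(1+t)^{-1+2\delta}\|H_t*b\|_{\ell^2}^2\,dt .
\end{align*}
Young's inequality and $d\ge2$ give
$$\|H_t*b\|_{\ell^2}\le\|H_t\|_{\ell^{6/5}}\|b\|_{\ell^{3/2}}\lesssim(1+t)^{-\frac16}\|b\|_{\ell^{3/2}},$$
and \eqref{SG} follows.

\medskip

{\bf Step 2}. Limit points. By Step 1, $\ex{n_x^2}_r\lesssim1$. Hence $(\mu_r)$ is tight, and expectations of admissible functions converge along weakly convergent subsequences. Let $\nu$ be a limit point as $r\uparrow\infty$. It is translation invariant and has density $\rho$. By Fatou's lemma it satisfies \eqref{SG} for local $G$, and by approximation for admissible $G$. In particular, the variance of $|B_R|^{-1}\sum_{x\in B_R}\tau_xF$ tends to zero for local $F$, so $\nu$ is ergodic.

By \eqref{jump},
$$LG(\eta)=\sum_{x,i}g_i(\eta(x))\,\big(D_{x+e_i}G+D_{x-e_i}G-2D_xG\big)(\eta-1_x).$$
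Thus \eqref{first} yields $|\partial_t\ex{F}_t|=|\ex{LP_tF}_0|\lesssim(1+t)^{-1+\delta}$ for local $F$. Consequently $\ex{P_sF}_r-\ex{F}_r\to0$ as $r\uparrow\infty$, and $\nu$ is stationary.

\medskip

{\bf Step 3}. Uniqueness. Let $\nu,\nu'$ be translation invariant, ergodic and stationary, both of density $\rho$. Start $(\eta,\eta')$ from $\nu\otimes\nu'$, use the same clocks for both, and put $\zeta=\eta-\eta'$. If $\zeta(x)\ne0$, one unit of discrepancy moves from $x$ to $x+e$ at rate $|g_e(\eta(x))-g_e(\eta'(x))|\ge\frac12$. By translation invariance,
$$
\frac d{dt}E|\zeta_t(0)|=-2\sum_eE\Big[|g_e(\eta_t(0))-g_e(\eta_t'(0))|\;;\;\zeta_t(0)\zeta_t(e)<0\Big].
$$
Let $\bar\nu$ be a limit point of the time averages of the law of $(\eta_t,\eta_t')$. It is translation invariant with marginals $\nu,\nu'$. It annihilates the coupled generator applied to bounded functions of finitely many sites. By the last display, the event $A_z=\{\zeta(0)\zeta(z)<0\}$ is $\bar\nu$-null for $|z|_1=1$.

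Suppose that $A_z$ is null whenever $|z|_1\le k$. Let $|z|_1=k+1$, and let $z'$ be a neighbor of $z$ with $|z'|_1=k$. Almost everywhere on $A_z$ we have $\zeta(z')=0$, so the process enters $A_{z'}$ at rate at least $\frac12$. But the rate of entering the null set $A_{z'}$ vanishes $\bar\nu$-almost surely. Hence $A_z$ is null.

By induction, $\zeta$ has almost surely a constant sign. Its spatial average is $\rho-\rho=0$ by the ergodic theorem. Therefore $\zeta=0$ and $\nu=\nu'$. With Step 2, this gives existence, uniqueness and convergence.

\medskip

{\bf Step 4}. Proof of \eqref{rep} and \eqref{lip}. Integrating \eqref{cov} against $\nu_\rho$ gives
\begin{equation}\label{repT}
\ex{F;G}=\ex{P_TF;P_TG}+\int_0^T\ex{\Gamma(P_tF,P_tG)}\,dt .
\end{equation}
By \eqref{SG} and \eqref{first}, $\ex{P_TF;P_TF}\lesssim(1+T)^{2\delta-d/3}(\sum_x\|D_xF\|)^2$, which tends to zero. This proves \eqref{rep}. For \eqref{lip}, couple $\pi_\rho$ and $\pi_{\rho'}$ monotonically and evolve them with the same clocks. The order persists, the difference has density $|\rho'-\rho|$, and we let $t\uparrow\infty$.

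\bigskip

{\sc Proof of Lemma \ref{Lsec}}.

{\bf Step 1}. A formula for the second sensitivity. Run $\eta$ and $\eta'=\eta+1_z$ with the same clocks, so that $\eta'_s=\eta_s+1_{Z_s}$. Let $K$ and $K'$ be the kernels of the two trajectories. Their generators differ only at the site $Z_s$. Put $\Psi_s(v)=\sum_xK_{s,t}(v,x)D_xF(\eta_t)$. By \eqref{sens} and Duhamel's formula,
\begin{align*}
D_zD_yP_tF(\eta)&=E\sum_xK'_{0,t}(y,x)\,D_{Z_t}D_xF(\eta_t)\\
&\quad+E\int_0^tK'_{0,s}(y,Z_s)\sum_i\big(a_i(\eta_s'(Z_s))-a_i(\eta_s(Z_s))\big)\Delta_i\Psi_s(Z_s)\,ds .
\end{align*}

{\bf Step 2}. Estimate. Lemma~\ref{Lker} holds for every trajectory. It bounds $K'$ and gives $|\Delta_i\Psi_s(v)|\lesssim(1+t-s)^{-1+\delta}H_{t-s}(v)$. It also gives $P(Z_s=v)\lesssim(1+s)^\delta H_s(z-v)$. Since $D_vD_xF$ vanishes unless both $v$ and $x$ lie in the support of $F$,
\begin{multline*}
\|D_zD_yP_tF\|\lesssim(1+t)^{3\delta}\Big(H_t(y)H_t(z)\\
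+\int_0^t\sum_vH_s(y-v)H_s(z-v)\frac{H_{t-s}(v)}{1+t-s}\,ds\Big).
\end{multline*}
We take the $\ell^{3/2}$ norm in $z$ and use $\|H_s\|_{\ell^{3/2}}\lesssim(1+s)^{-1/3}$ and \eqref{H}. The result is bounded by a constant times
$$
(1+t)^{3\delta}H_t(y)\Big((1+t)^{-\frac13}+\int_0^t\frac{(1+s)^{-\frac13}}{1+t-s}\,ds\Big)\lesssim(1+t)^{-\frac13+4\delta}H_t(y).
$$
This proves \eqref{second}. Estimate \eqref{conc} is then \eqref{SG} for $G=D_yP_tF$.

\bigskip

{\sc Proof of Lemma \ref{Lresp}}.

{\bf Step 1}. The response coefficient. For $r\in[0,\infty]$ put
$$\beta_{r,t}(F):=\sum_y\ex{D_yP_tF}_r .$$
By translation invariance, $\ex{D_yP_tn_x}_r=\ex{E_\eta K_{0,t}(y,x)}_r$ is a function of $y-x$, which we call $q_{r,t}(y-x)$. It sums to one in $x$, hence also in $y$. By \eqref{sens} we obtain
\begin{equation}\label{beta}
\beta_{r,t}(n_0)=1,\qquad|\beta_{r,t}(F)|\le\sum_x\|D_xF\| .
\end{equation}

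{\bf Step 2}. The central estimate. Let $1\le s\le t/2$ and $\beta=\beta_{r+t-s,s}(F)$. We claim that
\begin{equation}\label{central}
\|D_yP_t(F-\beta n_0)\|_{L^2(\mu_r)}\lesssim t^{2\delta}\big(s^{-\frac14}+(s/t)^{\frac12}\big)H_t(y).
\end{equation}
Identity \eqref{sens}, for the function $P_sF$ and the time $t-s$, reads
$$D_yP_tF(\eta)=E_\eta\sum_xK_{0,t-s}(y,x)\,D_xP_sF(\eta_{t-s}).$$
Let $m(x)=\ex{D_xP_sF}_{r+t-s}$, so that $|m|\lesssim s^\delta H_s$ and $\sum_xm(x)=\beta$. Write $q=q_{r,t-s}$. We make three replacements.

First, we replace $D_xP_sF(\eta_{t-s})$ by $m(x)$. By the deterministic bound on $K$, Jensen's inequality and \eqref{conc}, the error in $L^2(\mu_r)$ is
$$\lesssim\sum_xt^\delta H_{t-s}(y-x)\,s^{-\frac14}H_s(x)\lesssim t^\delta s^{-\frac14}H_t(y).$$
What remains is $\sum_xm(x)D_yP_{t-s}n_x(\eta)$.

Second, we replace $D_yP_{t-s}n_x$ by its mean $q(y-x)$. By \eqref{conc} for $n_x$, the error is $\lesssim s^\delta t^{-1/4}H_t(y)$.

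Third, we replace $q(y-x)$ by $q(y)$. The function $q$ inherits the bounds of Lemma~\ref{Lker}. For $|x|\le\sqrt t$ we thus have $|q(y-x)-q(y)|\lesssim|x|\,t^{-1/2+\delta}H_t(y)$. For $|x|>\sqrt t$ we use $H_s(x)\lesssim(s/t)H_t(x)$. By \eqref{H}, the error is $\lesssim t^{2\delta}(s/t)^{1/2}H_t(y)$.

Altogether, $\|D_yP_tF-\beta q(y)\|_{L^2(\mu_r)}$ is bounded by the right-hand side of \eqref{central}. Now apply this to $F-\beta n_0$, whose response coefficient vanishes by \eqref{beta}. This proves \eqref{central}.

\medskip

{\bf Step 3}. Passage to the limit. Let $t_k=2^{2^k}$, so that $t_{k+1}=t_k^2$. We use \eqref{central} with $t=t_{k+1}$ and $s=t_k$, take the expectation and sum over $y$:
\begin{equation}\label{cauchy}
|\beta_{r,t_{k+1}}(F)-\beta_{r+t_{k+1}-t_k,\,t_k}(F)|\lesssim t_k^{-\frac14+4\delta}.
\end{equation}
For $r=\infty$, this shows that $\beta_{\infty,t_k}(F)$ converges to a limit $\beta_*(F)$, with error $\lesssim t_k^{-1/4+4\delta}$.

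Given $t\ge8$, choose $s=t_k\in[t^{1/3},t^{2/3}]$. Then \eqref{central} and \eqref{first} give
\begin{equation}\label{resp2}
\|D_yP_t(F-\beta_*(F)n_0)\|_{L^2(\nu_\rho)}\lesssim(1+t)^{-\frac1{12}+3\delta}H_t(y)\le(1+t)^{-\frac2{25}}H_t(y).
\end{equation}
For $t\le8$ the same bound follows from \eqref{first}.

\medskip

{\bf Step 4}. Identification of $\beta_*(F)$. For admissible $V$ the Poisson measure satisfies $\frac d{d\rho}\pi_\rho(V)=\sum_y\pi_\rho(D_yV)$. Hence $\frac d{d\rho}\ex{F}_t=\beta_{0,t}(F)$. Summing \eqref{cauchy}, we get for $j<k$
$$|\beta_{0,t_k}(F)-\beta_{t_k-t_j,\,t_j}(F)|\lesssim t_j^{-\frac15}.$$
As $k\uparrow\infty$, the second term tends to $\beta_{\infty,t_j}(F)$ by Lemma~\ref{Lsg}. Therefore $\beta_{0,t_k}(F)\to\beta_*(F)$. By \eqref{beta} and dominated convergence, $\bar F(\rho_2)-\bar F(\rho_1)=\int_{\rho_1}^{\rho_2}\beta_*(F)\,d\rho$.

By \eqref{lip}, the values of $\beta_{\infty,t}(F)$ at two densities $\rho,\rho'$ differ by at most
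$$2\sum_y\min\Big\{\|D_yP_tF\|,\ |\rho'-\rho|\sum_z\|D_zP_tF\|\Big\}.$$
By \eqref{first}, this tends to zero with $|\rho'-\rho|$, uniformly in the rates. The convergence in Step 3 is uniform as well, so $\beta_*(F)$ has a modulus of continuity in $\rho$ that is independent of the rates. Thus $\bar F'=\beta_*(F)$, and \eqref{resp2} is \eqref{resp}.

\bigskip

{\sc Proof of Proposition \ref{P}}.

{\bf Step 1}. Sensitivity to a jump. We claim that
\begin{equation}\label{gain}
\ex{g_e(n_y)\,|\nabla_{y,e}P_t\tilde F|}\lesssim(1+t)^{-\frac12-\frac1{25}+\delta}H_t(y).
\end{equation}
For $\eta(y)\ge1$, put $u(v)=D_vP_t\tilde F(\eta-1_y)$. By \eqref{jump}, $\nabla_{y,e}P_t\tilde F(\eta)=\nabla_eu(y)$. We apply \eqref{interp} with $N=\lceil(1+t)^{1/2-1/25}\rceil$.

By \eqref{first}, the second differences contribute $\lesssim N(1+t)^{-1+\delta}H_t(y)$. For $v\in\{y,y+Ne\}$, estimate \eqref{second} allows us to put the missing particle back:
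$$|u(v)-D_vP_t\tilde F(\eta)|\le\|D_yD_vP_t\tilde F\|\lesssim(1+t)^{-\frac14}H_t(y).$$
By the Cauchy--Schwarz inequality, $\ex{n_y^2}\lesssim1$ and \eqref{resp}, the first term of \eqref{interp} thus contributes $\lesssim N^{-1}(1+t)^{-2/25}H_t(y)$. This proves \eqref{gain}.

\medskip

{\bf Step 2}. Conclusion. By \eqref{jump} and \eqref{first}, $\|\nabla_{y,e}P_t\tau_xG\|\lesssim(1+t)^{-1/2+\delta}H_t(y-x)$. We insert this and \eqref{gain} into \eqref{rep}:
\begin{align}
|\ex{P_s\tilde F;\tau_xG}|&\le\int_0^\infty\sum_{y,e}\ex{g_e(n_y)\,|\nabla_{y,e}P_{t+s}\tilde F|\,|\nabla_{y,e}P_t\tau_xG|}\,dt\nonumber\\
&\lesssim\int_0^\infty(1+t+s)^{-\frac12-\frac1{25}+\delta}(1+t)^{-\frac12+\delta}H_{2t+s}(x)\,dt.\label{abs}
\end{align}
Since $\frac1{25}-2\delta>\frac1{30}$, summation over $x$ gives \eqref{P2}. For $|a|\le\frac12$, splitting the integral at $t=|x|^2$ shows that
\begin{equation}\label{int}
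\int_0^\infty(1+t)^{-1-a}H_t(x)\,dt\lesssim(1+|x|)^{-d-2a}.
\end{equation}
With $s=0$ and $a=\frac1{30}$, this gives the first part of \eqref{P1}.

For the second part, note that $\sum_xD_yP_tn_x=1$, and hence $\sum_x\nabla_{y,e}P_tn_x=0$. By \eqref{abs} we may sum \eqref{rep} over $x$ under the integral, and the result is zero.

\bigskip

{\sc Proof of Theorem \ref{T}}.

Part (i) is contained in Lemmas \ref{Lsg} and \ref{Lresp}. We set
$$\tilde g_i=g_i(n_0)-\Phi_i'n_0,\qquad c(x)=\ex{n_0;n_x},\qquad b_i(x)=\ex{\tilde g_i;n_x}.$$

{\bf Step 1}. An exact equation. The dynamics and $\pi_\rho$ are invariant under $x\mapsto-x$. Hence so is $\nu_\rho$, and $c$ and $b_i$ are even. Differentiating \eqref{repT} at $T=0$ gives
$$\ex{Ln_0;n_x}+\ex{n_0;Ln_x}+\ex{\Gamma(n_0,n_x)}=0 .$$
We have $Ln_x=\sum_i\Delta_i[g_i(n_\cdot)](x)$, so each of the first two terms equals $\sum_i\Delta_i(\Phi_i'c+b_i)(x)$. The third equals $-2\sum_i\Phi_i\Delta_i1_0(x)$. Therefore
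$$\sum_i\Phi_i'\Delta_ic=\sum_i\Delta_i(\Phi_i1_0-b_i).$$
By \eqref{rep}, \eqref{first} and \eqref{int}, $|c(x)|\lesssim(1+|x|)^{-d+4\delta}$, so that $c\in\ell^2$. We may thus solve the equation by Fourier transform:
\begin{equation}\label{solve}
c=\sum_ik_i*(\Phi_i1_0-b_i),\qquad\hat k_i(\xi)=\frac{1-\cos\xi_i}{\sum_j\Phi_j'(1-\cos\xi_j)} .
\end{equation}
Since $b_i\in\ell^1$ by \eqref{P1}, the function $\hat c$ is bounded.

\medskip

{\bf Step 2}. The kernels $k_i$. Let $\varphi$ be a smooth cut-off, supported in the unit ball and equal to one near the origin. Write
$$\hat k_i=\varphi\,\frac{\xi_i^2}{\sum_j\Phi_j'\xi_j^2}+\omega_i .$$
Then $\omega_i$ is smooth on the torus away from the origin, and $|\partial^\alpha\omega_i|\le C_\alpha|\xi|^{2-|\alpha|}$. By a dyadic decomposition, its Fourier coefficients are $O(|x|^{-d-2})$. For $|x|\ge1$, the inverse transform of the first term is $-\partial_i^2\mathcal G(x)$ up to a rapidly decaying error, where $\mathcal G$ is the fundamental solution of $-\sum_j\Phi_j'\partial_j^2$ in $\R^d$. Explicit differentiation gives $Q=-\sum_i\Phi_i\partial_i^2\mathcal G$. Hence
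\begin{equation}\label{ki}
\sum_i\Phi_ik_i(x)=Q(x)+O(|x|^{-d-2}).
\end{equation}
We also obtain $|k_i(x)|\lesssim(1+|x|)^{-d}$, and $|k_i(x-y)-k_i(x)|\lesssim|y|\,|x|^{-d-1}$ for $|y|\le|x|/2$.

\medskip

{\bf Step 3}. Proof of (ii). By \eqref{P1}, $b_i$ has sum zero and is $O((1+|y|)^{-d-1/15})$. Thus
$$k_i*b_i(x)=\sum_y\big(k_i(x-y)-k_i(x)\big)b_i(y).$$
By Step 2, the terms with $|y|\le|x|/2$ contribute $O(|x|^{-d-1/15})$, and the others contribute $O(|x|^{-d-1/15}\log(2+|x|))$. With \eqref{solve} and \eqref{ki}, we obtain $c(x)=Q(x)+O(|x|^{-d-1/20})$. For general local $F,G$,
$$\ex{F;\tau_xG}=\bar F'\bar G'\,c(x)+\ex{\tilde F;\tau_xG}+\bar F'\,\ex{n_0;\tau_x\tilde G}.$$
The last two terms are $O(|x|^{-d-1/15})$ by \eqref{P1}. This proves \eqref{main}.

\medskip

{\bf Step 4}. Proof of (iii). In this step, constants may depend on $f$. Let $(\eta_t)$ be the stationary process and $Y_t(u)=\lambda^{-d/2}\sum_xu(x)(\eta_t(x)-\rho)$. Put $f_t=\exp(t\sum_i\Phi_i'\Delta_i)f(\cdot/\lambda)$ and $T=A\lambda^2$, with $A$ fixed for the moment. Dynkin's formula gives
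$$
Y_T(f_0)=Y_0(f_T)+\mathcal M_T+\lambda^{-\frac d2}\int_0^T\sum_{x,i}\Delta_if_{T-t}(x)\,\tau_x\tilde g_i(\eta_t)\,dt,
$$
where $\mathcal M$ is a martingale.

The last term has mean zero. Since $\|\Delta_if_t\|_{\ell^2}\lesssim\lambda^{d/2-2}$, estimate \eqref{P2} bounds its variance by $C\lambda^{-4}T^{2-1/30}$, which tends to zero as $\lambda\uparrow\infty$.

The jumps of $\mathcal M$ are $O(\lambda^{-d/2-1})$, and its predictable quadratic variation at time $T$ is
$$\lambda^{-d}\int_0^T\sum_{x,e}g_e(\eta_t(x))\,(\nabla_ef_{T-t}(x))^2\,dt .$$
By \eqref{SG}, the standard deviation of this quantity is
$$\lesssim\lambda^{-d}T\sup_{t,e}\|\nabla_ef_t\|_{\ell^3}^2\lesssim A\lambda^{-d/3}.$$
By Plancherel's identity, its mean converges to
$$V_A=\int_{\R^d}\Big(1-\exp\big(-2A\textstyle\sum_i\Phi_i'\xi_i^2\big)\Big)S(\xi)|\hat f(\xi)|^2\displaystyle\frac{d\xi}{(2\pi)^d}.$$
The martingale central limit theorem shows that $\mathcal M_T$ converges in law to the centered Gaussian of variance $V_A$.

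Finally, since $\hat c$ is bounded, the variance of $Y_0(f_T)$ is $\lesssim\lambda^{-d}\|f_T\|_{\ell^2}^2$. This tends to zero when first $\lambda\uparrow\infty$ and then $A\uparrow\infty$. Part (iii) follows.

\bigskip

{\sc Proof of Corollary \ref{C}}.

We indicate the dependence on $\e$ by a superscript. For admissible $G$ we have $\nu_\rho^\e(L^\e G)=0$ and $|(L^\e-L^0)G|\le C(G)\,|\e|\,|\cdot|_w$. Taking $G=P^0_sF$ and integrating over $s\le t$, we get $|\nu^\e_\rho(P^0_tF)-\nu^\e_\rho(F)|\le C(t,F,\rho)|\e|$ for local $F$. Hence every limit point of $\nu^\e_\rho$ as $\e\to0$ is stationary for independent walks. As in Step 2 of the proof of Lemma~\ref{Lsg}, it is ergodic with density $\rho$. By uniqueness it equals $\pi_\rho$.

Thus $\nu^\e_\rho(h_i(n_0))\to\psi_i(\rho)$. The derivatives in $\rho$ are bounded and equicontinuous by Lemma~\ref{Lresp}, so they converge too. This gives $\Phi_i=\rho+\e\psi_i+o(\e)$ and $\Phi_i'=1+\e\psi_i'+o(\e)$, and hence the expansion of $\chi_i$.

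If $h_i-h_j$ is not linear, then $\psi=\psi_i-\psi_j$ is an entire function that is not a multiple of $\rho$. So $\psi-\rho\psi'$ vanishes only on a discrete set. Outside this set, $\chi_i\ne\chi_j$ for all small $\e\ne0$.

\end{document}
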